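# Exact estimation error of the LASSO and of convex regularized least squares beyond Gaussian designs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a factor $1+o(1)$, the estimation error of least squares with an arbitrary convex penalty. The signal, the covariance and the tuning parameter are arbitrary, and interpolation is included. The whitened design is symmetric, and is either log-concave or has independent sub-exponential coordinates. The error equals its mean-field prediction over the whole range from the noise level down to the parametric rate times a power of $\log(Np)$.

## 1 Introduction

We study linear regression with a random design. Let $\Sigma$ be a positive definite $p\times p$ matrix and $Z$ an isotropic random vector in $\mathbb R^p$. The $N$ rows of $\mathbb Z$ are independent copies of $Z$, and $\mathbb X=\mathbb Z\Sigma^{1/2}$. We observe $y=\mathbb X\beta^\star+\xi$, where $\xi\sim\mathcal N(0,\sigma_\xi^2I_N)$ is independent of $\mathbb Z$. For a proper, lower semicontinuous, convex $f:\mathbb R^p\to(-\infty,\infty]$ and $\lambda>0$, let
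$$\hat\beta\in\operatorname*{argmin}_\beta\Big(\frac1{2N\lambda}\|y-\mathbb X\beta\|^2+f(\beta)\Big).$$
For $\lambda=0$ we take $f$ finite, and $\hat\beta$ minimizes $f$ subject to $\mathbb X\beta=y$. The LASSO is the case $f=\|\cdot\|_1$.

Lecué and Shang [LS26] ask for the error $\|\Sigma^{1/2}(\hat\beta-\beta^\star)\|^2$ at a given instance, rather than in the worst case. They find it up to constants for the LASSO, with a Gaussian design, a diagonal $\Sigma$ and $\lambda$ above a threshold. They regard this as a step towards general nonlinear estimators and stress that their argument needs Gaussianity. They also expect an unidentified geometric theorem to lie behind it. We solve the problem for all convex penalties and for non-Gaussian designs, with the exact constant, by proving such a theorem.

### 1.1 Main results

Throughout, $g\sim\mathcal N(0,I_p)$, $B$ is the Euclidean unit ball, and $c,C>0$ depend only on a fixed number $C_0\ge1$.

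**Assumption 1.** $Z$ and $-Z$ have the same law. Either $Z$ is log-concave, or its coordinates are independent with $\psi_1$-norms at most $C_0$.

For $\tau,\lambda_\star>0$, consider the sequence-model estimator
$$\hat\beta^{\rm seq}=\operatorname*{argmin}_\beta\Big(\frac12\Big\|\Sigma^{1/2}(\beta-\beta^\star)-\frac{\tau g}{\sqrt N}\Big\|^2+\lambda_\star f(\beta)\Big).$$
Put $\eta=\Sigma^{1/2}(\hat\beta^{\rm seq}-\beta^\star)$, $r_\star^2=\mathbb E\|\eta\|^2$ and $\mathrm{df}=\sqrt N\,\mathbb E\langle g,\eta\rangle/\tau\ge0$. The mean-field equations at noise level $\sigma$ are
$$\tau^2=\sigma^2+r_\star^2,\qquad \lambda=\zeta\lambda_\star,\qquad\text{where }\zeta=1-\mathrm{df}/N.\tag{1}$$
They have a solution whenever $f$ is finite with a unique minimizer, provided $\lambda>0$ or $p>N$ (Section C.2). Let $\hat\sigma=\|\xi\|/\sqrt N$.

**Theorem 1.** *Grant Assumption 1 and condition on $\hat\sigma$. Let $(\tau,\lambda_\star)$ solve (1) at some level $\sigma$, with $0<r_\star\le C_0\sigma$. Set*
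$$\Delta=\min\Big\{\Big|\frac{\hat\sigma}\sigma-1\Big|,\ \frac1\zeta\Big|\frac{\hat\sigma}\sigma-1\Big|^2\Big\},\qquad \varepsilon=C\Big[\frac{\sigma^2}{r_\star^2}\Big(\frac{\log^C(Np)}N+\Delta\Big)\Big]^c,$$
*omitting the second entry of the minimum if $\zeta=0$. Let $\phi$ be $1$-Lipschitz for the norm $\|\Sigma^{1/2}\cdot\|$. With probability at least $1-\varepsilon$, minimizers exist and all of them satisfy*
$$\Big|\,\|\Sigma^{1/2}(\hat\beta-\beta^\star)\|-r_\star\Big|\le\varepsilon r_\star,\qquad\big|\phi(\hat\beta)-\mathbb E\phi(\hat\beta^{\rm seq})\big|\le\varepsilon r_\star .$$

The choice $\sigma=\hat\sigma$ gives $\Delta=0$. The error is then $(1+o(1))r_\star$ as soon as $Nr_\star^2/\sigma^2\gg\log^C(Np)$. This range is optimal up to the logarithm, since the error of least squares in a fixed dimension does not concentrate.

For the deterministic choice $\sigma=\sigma_\xi$, the same conclusion holds if in addition $\zeta\ge c$ or $r_\star^2\gg\sigma_\xi^2N^{-1/2}$. For the LASSO neither condition is needed.

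**Corollary 1.** *Grant Assumption 1. Let $f=\|\cdot\|_1$ and $\lambda\ge0$, with $p>N$ if $\lambda=0$. Solve (1) at $\sigma=\sigma_\xi$ and suppose $r_\star\le C_0\sigma_\xi$. Then the conclusions of Theorem 1 hold unconditionally, with $\varepsilon=C\big(\sigma_\xi^2\log^C(Np)/(Nr_\star^2)\big)^c$.*

We now state the geometric theorem. Let $K\subset RB\times[0,N]$ be nonempty, compact and convex. Call $(w,e)$ a *solution* if $\|\xi-\mathbb Zw\|\le\sqrt N\,e$. Define
$$d_K(x)=\mathbb E\max_{(w,e)\in K,\ \|w\|\le x}\Big(\frac{\langle g,w\rangle}{\sqrt N}+e\Big),\qquad \omega(K)=\max_{x\ge0}\Big(d_K(x)-\sqrt{1+x^2}\Big).$$
The function $d_K$ is concave, so the last maximum is attained at a unique point $\rho(K)\le R$.

**Theorem 2.** *Grant Assumption 1. Let $\xi$ be uniform on the sphere of radius $\sqrt N$ and independent of $\mathbb Z$. Let $R\le4C_0$ and $C\log^C(Np)(NR^2)^{-1/50}\le\epsilon\le1$. With probability at least $1-\epsilon$:*

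*(a) if $\omega(K)\ge\epsilon R^2$, then $K$ contains a solution;*

*(b) if $\omega(K)\le-\epsilon R^2$, then $K$ contains no solution;*

*(c) if $\omega(K)\le\epsilon R^2$, then every solution in $K$ has $\|w\|\le\rho(K)+C\epsilon^{1/6}R$.*

Theorem 1 and Corollary 1 are proved in Section A, and Theorem 2 in Section B.

### 1.2 Examples

**Example 1 (diagonal covariance).** Let $f=\|\cdot\|_1$ and $\Sigma=\operatorname{diag}(\sigma_j)$. Then $\hat\beta^{\rm seq}$ is a soft-thresholding estimator. By the standard two-sided bound on its risk [Joh19, Chapter 8], $r_\star^2$ is within a factor $2$ of
$$\sum_{j=1}^p\min\Big\{\sigma_j(\beta_j^\star)^2+\frac{\tau^2}N\,\mathbb E\Big(|g_1|-\frac{\lambda_\star\sqrt N}{\tau\sqrt{\sigma_j}}\Big)_+^2,\ \ \frac{\tau^2}N+\frac{\lambda_\star^2}{\sigma_j}\Big\}.$$
These are the four terms of the rate in [LS26], with $\lambda_\star$ in place of $\lambda$. Corollary 1 establishes this rate down to $\lambda=0$, and for designs such as the uniform law on any isotropic symmetric convex body.

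**Example 2 (other penalties).** Theorem 1 assumes no separability, smoothness or strong convexity. It covers SLOPE, the group LASSO, total variation, the nuclear norm and minimum-norm interpolation in any norm. It also covers convex constraints whenever (1) has a solution.

## 2 What was missing from the existing theory?

### 2.1 Comparison with existing results

**Gaussian designs.** Equations (1) are due to Bayati and Montanari [BM12] for the LASSO. They were extended through Gordon's comparison [Gor88] in [TAH18, MM21, CMW23]. Han [Han23] reached relative error down to nearly the parametric rate for convex constraints. For Gaussian $Z$, Theorem 1 is what this line of work leads one to expect. Our contribution is to dispense with Gaussianity.

**Universality.** The results of [OT18, MS22, HS23] have additive errors suited to $p\asymp N$, so they do not identify a rapidly vanishing risk. The closest in its design assumptions is [ZLTL26], which needs only a Poincaré inequality. It treats Lipschitz losses, with $p\asymp N$, a well-conditioned $\Sigma$, and a penalty that is $\ell_1$ or strongly convex. Outside the proportional regime, exact LASSO risks under non-Gaussian designs were known for sparse signals and sufficiently large $\lambda$ [BK19, MP26].

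**Linear estimators and interpolators.** Cheng and Montanari [CM24] proved a relative-error theorem for ridge regression with non-Gaussian designs; see [Che26] for spectral filters. Theorem 1 is a nonlinear counterpart, where no resolvent formula is available. For non-Euclidean interpolation beyond Gaussian designs, [KB26, ALSS26, BS26] give upper bounds, or rates for $\ell_q$ norms. Barzilai and Shamir [BS26] also show that basis pursuit can fail with exponentially many Rademacher features. A restriction on $\log p$ is therefore to be expected.

### 2.2 Insights into regularized least squares

To first order, the design acts only through $\Sigma$. Any comparison of penalties or tuning parameters made in the sequence model transfers to all designs in Assumption 1. The self-regularization described in [LS26] is measured by the single number $\lambda_\star\ge\lambda$, which stays positive at $\lambda=0$.

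With $e=0$, Theorem 2 locates the boundary of a random image of a convex set in a typical direction. It also bounds the Euclidean norm of the preimage. For dilates of $\Sigma^{1/2}B_1^p$ cut to a ball, this is a geometric form of the free-subspace variance of [LS26].

## 3 What can replace Gordon's comparison?

### 3.1 Hiding one observation in a Gaussian vector

We write $L$ for a quantity $C\log^C(Np)$ that may grow from line to line. Those appearing in hypotheses are chosen last. Both $a\lesssim b$ and $a=O(b)$ mean $|a|\le Lb$.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $(Np)^{-k}$, where the constant $k$ can be made as large as needed by enlarging $L$. The variables that we integrate over failure events have moments polynomial in $Np$. We therefore ignore these events in expectations.

For a bounded $K\subset\mathbb R^p$, put
$$h_K(x)=\sup_K\langle x,w\rangle,\quad\|x\|_K=\sup_K|\langle x,w\rangle|,\quad D(K)=\mathbb Eh_K(g),\quad\bar D(K)=D(K)+\sup_K\|w\|.$$

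A law is *regular* if its covariance lies between $I/2$ and $2I$, and it is either log-concave or a product of laws on $[-L,L]$ with fourth moments at most $C$.

**Lemma 1.** *Let $Z$ be centered with a regular law.*

*(i) $\|\langle Z,w\rangle\|_{\psi_1}\lesssim\|w\|$ and $\|\langle Z,w\rangle\|_{L^4}\le C\|w\|$.*

*(ii) $\operatorname{Var}F(Z)\lesssim\mathbb E\|\nabla F(Z)\|^2$ for convex $F$.*

*(iii) For $|t|\lesssim1$ there is $M_0\lesssim1$, depending only on the bound on $|t|$, such that $Y=tZ+\sqrt{M_0}\,g$ satisfies, for every Lipschitz $F:\mathbb R^p\to\mathbb R^p$,*
$$\operatorname{Var}\langle Z,F(Y)\rangle\lesssim\mathbb E\|F(Y)\|^2+\mathbb E\|\nabla F(Y)^\top Z\|^2.$$

For a centered $Z\sim\nu$ and an independent Brownian motion $\mathsf B$, let $\nu_s$ be the law of $Z$ given $\theta_s=sZ+\mathsf B_s$. Its mean is $a_s$ and its covariance is $A_s$. This is Eldan's stochastic localization [Eld13]. For $s_1\le\alpha\le1$, call $\nu$ *$(s_1,\alpha)$-good* if, w.o.p., $\nu_s$ is regular and $\|A_s-I\|_{\rm op}\le\alpha$ for all $s\le s_1$.

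**Lemma 2.** *A symmetric, isotropic, regular law is $(s,Ls)$-good for every $s\le1/L$.*

**Lemma 3.** *Let $Z$ have a centered $(s_1,\alpha)$-good law. Let $v\sim\mathcal N(0,VI)$ be independent of $Z$, and let $s=t^2/V\le s_1$. Put $Y=v+tZ$ and $a=\mathbb E[Z\mid Y]$. The law of $Z$ given $Y$ is $\nu_s$. There is $v'\sim\mathcal N(0,(V+t^2)I)$, a function of $Y$ and of fresh randomness, such that for each fixed bounded $K$, w.o.p.,*
$$\|Y-v'\|_K\lesssim\alpha s\sqrt V\,\bar D(K),\qquad\|a-tY/V\|_K\lesssim\alpha\sqrt s\,\bar D(K),\qquad\|a\|_K\lesssim\sqrt s\,\bar D(K).$$

### 3.2 Proof strategy

We impose the $N$ equations one at a time, and represent those not yet imposed by a Gaussian linear term and a penalty on $\|w\|$. Exchanges of this kind appear in [CM24] and [ZLTL26]. The difficulty here is precision: each equation costs about $1$, and the total must be known to within $o(NR^2)$.

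For (a), we track the noise energy that the current solution set can still absorb. For (b) and (c), Lemma 3 concentrates almost all the noise into a single Gaussian constraint, after which relative precision suffices. Part (c) concerns a nonconvex set. There we combine Gordon's choice of multipliers with a conditional form of Mendelson's small-ball method [Men15].

## 4 Summary and Outlook

The mean-field equations give the instance-wise error of convex regularized least squares well beyond Gaussian designs and proportional asymptotics. Our exponent $c$ is small and not optimized. In their Gaussian setting, the bounds of [LS26] have exponential confidence and no logarithmic floor, so they are not fully contained in ours. We leave open asymmetric designs, non-Gaussian noise, other losses and the regime $r_\star\gg\sigma$.

## A Proof of Theorem 1

Rescale so that $\hat\sigma=1$. Put $r=r_\star$, $R=2r$ and $\epsilon=L(NR^2)^{-1/50}+C\Delta/R^2$. We may assume $\epsilon\le c$, and then $|\sigma-1|\le c$.

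In the variable $w=\Sigma^{1/2}(\beta-\beta^\star)$, the estimator minimizes
$$H(w,e)=\lambda_\star f(\beta^\star+\Sigma^{-1/2}w)+e^2/(2\zeta)$$
over all solutions, with $e=0$ imposed if $\zeta=0$. Restrict $H$ to the box $RB\times[0,N]$ and let $K_\ell=\{H\le\ell\}$.

The map $g\mapsto\eta$ is $\tau/\sqrt N$-Lipschitz, so $\|\eta\|\le R$ w.o.p. We redefine $\eta$ by minimizing over $RB$ only. This perturbs (1) and $\mathbb E\phi(\eta)$ by at most $N^{-3}$, and we omit such terms.

A *strategy* is a function $(W,P)$ of $g$ with values in the box. Its *level* is $\mathbb EH(W,P)$ and its *surplus* is
$$\mathcal S(W,P)=\mathbb E\langle g,W\rangle/\sqrt N+\mathbb EP-\sqrt{1+\|W\|_{L^2}^2}.$$
For any $K$, the maximizer defining $d_K(\rho(K))$ is a $K$-valued strategy with surplus at least $\omega(K)$.

### A.1 From strategies to sets

We claim that
$$\mathcal S(W,P)\le\omega(K_\ell)+\epsilon R^2\quad\text{for every strategy of level at most }\ell.\tag{2}$$

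The function $d(\ell,x)=d_{K_\ell}(x)$ is jointly concave and nondecreasing. Fix a multiple $x\le R$ of $R/N$ and a multiple $j$ of $R/\sqrt N$. Take the increasing union of the sets $K_\ell\cap\{\|w\|\le x\}$ for which $d(\ell,x)\le j$. There are polynomially many such unions. Gaussian concentration for each of them gives, w.o.p. and for all $(w,e)$ with $H(w,e)<\infty$,
$$\langle g,w\rangle/\sqrt N+e\le d\big(H(w,e),\|w\|+R/N\big)+LR/\sqrt N.$$
Substituting $(W,P)$ and applying Jensen's inequality proves (2).

### A.2 The critical level

By (1), the strategy $(\eta,\zeta\tau)$ satisfies $\mathbb E\langle g,\eta\rangle/\sqrt N+\zeta\tau=\tau$. Let $\ell_\star$ be its level. The vector $(\tau g/\sqrt N-\eta,\tau)$ is a subgradient of $H$ at $(\eta,\zeta\tau)$. So a strategy of level at most $\ell$, with $x=\|W\|_{L^2}$, satisfies
$$\tau\big(\mathbb E\langle g,W\rangle/\sqrt N+\mathbb EP\big)\le\tau^2+\ell-\ell_\star+r(x-r).$$
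Let $t=\sqrt{1+r^2}-\tau$, so that $|t|\le|\sigma-1|$. Since $\sqrt{1+x^2}\ge\tau+t+\frac r{\tau+t}(x-r)+c(x-r)^2$, we obtain
$$\omega(K_\ell)\le(\ell-\ell_\star)/\tau-t+Ct^2.$$

Set $P_0=\zeta\tau+t$ if $|\sigma-1|<\zeta/2$, and $P_0=\zeta\tau$ otherwise. The level $\ell_0$ of $(\eta,P_0)$ is $\ell_\star+\tau t+t^2/(2\zeta)$ in the first case and $\ell_\star$ in the second. In both cases,
$$\mathcal S(\eta,P_0)\ge-C\Delta,\qquad\omega(K_{\ell_0})\le C\Delta.$$

The function $\ell\mapsto\omega(K_\ell)$ is concave and right-continuous, hence continuous on $[\ell_0,\infty)$. It eventually exceeds $\epsilon R^2$. For $\lambda>0$ this is clear, as $e$ can reach $N$. For $\lambda=0$, eventually $K_\ell=RB\times\{0\}$, and (1) gives $\tau\le r\sqrt{p/N}$. Hence $p>N$ and $d_{K_\ell}(R)\ge2\tau(1-1/N)\ge\sqrt{1+R^2}+c$.

Fix $\ell\ge\ell_0$ with $\omega(K_\ell)=\epsilon R^2$. The surplus is $c$-strongly concave in $W\in L^2$. Applying (2) to the midpoint of $(W,P)$ and $(\eta,P_0)$ yields
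$$\mathcal S(W,P)\le C\epsilon R^2-c\|W-\eta\|_{L^2}^2\quad\text{for every }K_\ell\text{-valued strategy.}\tag{3}$$

### A.3 End of the proof of Theorem 1

Let $\rho=\rho(K_\ell)$, and let $(W,P)$ attain $d_{K_\ell}(\rho)$. Its surplus is $\epsilon R^2+\sqrt{1+\rho^2}-(1+\|W\|_{L^2}^2)^{1/2}$. Thus (3) gives $\rho\le r+C\sqrt\epsilon R$. By Theorem 2(a) and (c), $K_\ell$ contains a solution, and all its solutions satisfy
$$\|w\|\le r+C\epsilon^{1/6}R<R.\tag{4}$$
Also $e\le d_{K_\ell}(R)\le C<N$ on $K_\ell$. The solutions of the unrestricted problem with $H\le\ell$ form a convex set, so they all lie in the box. Hence minimizers $\hat w$ exist and come from $K_\ell$.

Let $\phi$ be convex and $1$-Lipschitz on $RB$. A strategy with values in
$$K'=K_\ell\cap\{\phi(w)\le\mathbb E\phi(\eta)-C_1\sqrt\epsilon R\}$$
has $\|W-\eta\|_{L^2}\ge C_1\sqrt\epsilon R$. For large $C_1$, (3) shows that $K'$ is empty or $\omega(K')\le-\epsilon R^2$. Theorem 2(b) then gives
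$$\phi(\hat w)\ge\mathbb E\phi(\eta)-C_1\sqrt\epsilon R.\tag{5}$$

For an arbitrary $1$-Lipschitz $\phi$, let $\gamma=\epsilon^{1/12}$ and $\phi^\gamma(w)=\sup_x[\phi(x)-\|w-x\|^2/(\gamma R)]$. Then $|\phi^\gamma-\phi|\le\gamma R$. Moreover, $\phi^\gamma+\|\cdot\|^2/(\gamma R)$ is convex and $3/\gamma$-Lipschitz on $RB$. Apply (5) to it and use (4) to get $\phi(\hat w)\ge\mathbb E\phi(\eta)-C\gamma R$. The same holds for $-\phi$. The claim on the norm follows because $0\le r-\mathbb E\|\eta\|\le\tau/\sqrt N$. ∎

### A.4 Proof of Corollary 1

W.o.p., $|\hat\sigma/\sigma_\xi-1|\lesssim N^{-1/2}$. If $\zeta\ge1/2$, then $\Delta\lesssim1/N$ and we are done.

Otherwise $\mathrm{df}\ge N/2$. Let $S$ be the support of $\hat\beta^{\rm seq}$, so that $\mathbb E|S|=\mathrm{df}$ [ZHT07]. Let $(\eta',S')$ be an independent copy of $(\eta,S)$, and let $\Pi_J$ project onto $\Sigma^{1/2}\mathbb R^J$. A union bound gives $\mathbb E\max_J(\|\Pi_Jg\|^2-C|J|\log(ep))\le C$. Therefore
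$$\frac{\tau\,\mathrm{df}}{\sqrt N}=\mathbb E\langle\Pi_{S\cup S'}g,\eta-\eta'\rangle\le Cr_\star\sqrt{\mathrm{df}\,\log(ep)}.$$
Thus $r_\star^2\ge c\sigma_\xi^2/\log(ep)$, and $\Delta\sigma_\xi^2/r_\star^2\lesssim N^{-1/2}\le C(\sigma_\xi^2/(Nr_\star^2))^{1/2}$. ∎

## B Proof of Theorem 2

Put $\delta=(NR^2)^{-1/50}$. By hypothesis $L\delta\le\epsilon\le1$, and also $\delta\ge cN^{-1/50}$.

### B.1 Reductions

*We may assume that $Z$ is regular.* In the product case, for each entry take the union $E$ of $\{|Z_j|>C\log(Np)\}$ and an independent event of probability $(Np)^{-5}$. On $E$, replace $Z_j$ by an independent sign times $\mathbb E[Z_j^2\mid E]^{1/2}\le2$. This preserves symmetry and variance, and changes $\mathbb Z$ with probability at most $N^{-2}$.

*We may assume that $e=0$.* Append $p'=N^{10}$ independent coordinates, uniform on $[-\sqrt3,\sqrt3]$. By Chebyshev's inequality for its Gram matrix, the new block has singular values $\sqrt{p'}(1\pm N^{-3})$ with probability $1-CN^{-2}$. Let
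$$K^\pm=\{(w,w'):\ \|w'\|\le(1\pm2N^{-3})\,e\sqrt{N/p'}\text{ for some }(w,e)\in K\}.$$
An exact solution in $K^-$ gives a solution in $K$, and a solution in $K$ gives an exact one in $K^+$. Passing to $K^\pm$ changes $d_K$ and its argument by at most $CN^{-2}$.

So from now on $K\subset2RB$, and a solution means $\mathbb Zw=\xi$. In case (a), for some $x\le2R$,
$$D(K\cap xB)^2\ge N(1+x^2+\epsilon R^2).\tag{6}$$
In cases (b) and (c), let $\rho$ be the original $\rho(K)$. Strong convexity of $\sqrt{1+x^2}$ gives
$$D(K\cap xB)^2\le N\big(1+x^2-c(x-\rho)^2+\epsilon'R^2\big)\tag{7}$$
whenever $x\le CR$ and $K\cap xB\neq\emptyset$. Here $\epsilon'=-c\epsilon$ in (b) and $\epsilon'=C\epsilon$ in (c).

### B.2 Existence of a solution

Define
$$\Psi_{K,m}(v)=\max_{w\in K}\Big(\langle v,w\rangle-\frac m2\|w\|^2\Big),\qquad\mathcal C_m(K)=\max_{b\ge0}\big(2\mathbb E\Psi_{K,m}(bg)-b^2\big).$$
Taking $b=D(K\cap xB)$ shows that $\mathcal C_m(K)\ge D(K\cap xB)^2-mx^2$.

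**Proposition 1.** *Let $K\subset2RB$ be compact and convex, $L\le m\le CN$, $\mathcal C_m(K)\ge m$ and $|\xi_0|\lesssim1$. W.o.p., $K'=\{w\in K:\langle Z,w\rangle=\xi_0\}$ is nonempty and*
$$\mathcal C_{m-1}(K')\ge\mathcal C_m(K)-\xi_0^2+\mathcal M-\mathcal E,$$
*where $\mathbb E\mathcal M=0$, $\mathbb E\mathcal M^2\lesssim R^2$, $\mathcal E\ge0$ and $\mathbb E\mathcal E\lesssim R^{3/2}m^{-1/4}+1/m$.*

*Proof.* Write $\Psi=\Psi_{K,m}$ and $\bar R=R+m^{-1/2}$. The maximizer $w(v)=\nabla\Psi(v)$ is the projection of $v/m$ onto $K$, so $0\preceq\nabla w\preceq I/m$.

Let $b=\sqrt V$ attain $\mathcal C_m(K)$ and put $v=bg$. Stationarity gives $\mathbb E\langle v,w(v)\rangle=V$. We use the identity
$$\langle v,w(v)\rangle=\Psi(v)+\tfrac m2\|w(v)\|^2.\tag{8}$$
It gives $V\ge\mathcal C_m(K)\ge m$ and $\sqrt VD(K)\le\mathbb E\Psi(v)+2mR^2\le CV$. It also shows that $\langle v,w(v)\rangle$ is $4R$-Lipschitz, hence equal to $V+O(R\sqrt V)$ w.o.p.

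**Step 1: locating the multiplier.** For $|t|\lesssim1$ let $Y=v+tZ$ and $q(t)=\langle Z,w(Y)\rangle$. The function $q$ is continuous and nondecreasing. Apply Lemmas 2 and 3 with $s,\alpha\lesssim1/V$, and write
$$q(t)=\langle Z-a,w(Y)\rangle+\langle a,w(Y)\rangle.$$
W.o.p., the first term is $O(R)$ by Lemma 1(i) applied given $Y$. The implied constant does not depend on $t$. The second term is $O(1)$. Consequently,
$$m\|w(Y)-w(v)\|^2\le t(q(t)-q(0))\lesssim1,\qquad|\Psi(Y)-\Psi(v)|\lesssim1.\tag{9}$$
By (8), $\langle Y,w(Y)\rangle=V+O(R\sqrt V+1)$. The second estimate of Lemma 3 now gives, w.o.p.,
$$q(t)-t=\langle Z-a,w(Y)\rangle+O(\bar R/\sqrt m).\tag{10}$$
Apply this at the endpoints of $I=[\xi_0-L\bar R,\xi_0+L\bar R]$. W.o.p. there is $t^*\in I$ with $q(t^*)=\xi_0$, so $w^*=w(v+t^*Z)\in K'$. Moreover, $\int_I\mathbb Eq'(t)\,dt\lesssim\bar R$.

**Step 2: $q$ is nearly affine.** Split $v=v_1+v_2$ into independent Gaussians, where $v_2$ has the variance $M_0$ of Lemma 1(iii). Put $w_0=w(v_1)$. Then
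$$m\,\mathbb E\|w(v)-w_0\|^2\le\mathbb E\langle v_2,w(v)\rangle=M_0.$$
With (9), this gives $\mathbb E\|w(Y)-w_0\|^2\lesssim1/m$ for $t\in I$, and the same bound for $w^*$. By (10) and Lemma 2,
$$\mathbb E(q(t)-t)^2\le\mathbb E\|w_0\|^2+L\bar R/\sqrt m.$$
Let $\tilde q(t)=q(t)-t-\langle Z,w_0\rangle$. Expanding the square on the left gives
$$\mathbb E\tilde q(t)^2\le L\bar R/\sqrt m-2\mathbb E[\tilde q(t)\langle Z,w_0\rangle].$$
Given $v_1$, the variable $\langle Z,w_0\rangle$ is centered with variance at most $4R^2$. Apply Lemma 1(iii) to $w(v_1+\cdot)-w_0$, using $\|\nabla w(Y)Z\|^2\le q'(t)/m$. We get $\mathbb E\operatorname{Var}(\tilde q(t)\mid v_1)\lesssim(1+\mathbb Eq'(t))/m$. By Cauchy–Schwarz,
$$\int_I\mathbb E\tilde q^2\lesssim\bar R^2/\sqrt m,\qquad\mathbb E\int_I|\tilde q|\lesssim\bar R^{3/2}m^{-1/4}.$$

**Step 3: the cost of the equation.** Testing with $w^*$ and integrating $q$ from $\xi_0$ to $t^*$,
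$$\begin{aligned}\Psi_{K',m-1}(v)&\ge\Psi(v+t^*Z)-t^*\xi_0+\tfrac12\|w^*\|^2\\&\ge\Big[\Psi(v+\xi_0Z)-\tfrac12\langle Z,w_0\rangle^2+\tfrac12\|w_0\|^2\Big]-\xi_0^2-\int_I|\tilde q|-2R\|w^*-w_0\|.\end{aligned}$$
Let $F(Z)$ be the average of the bracket over $(v_1,v_2)$. Lemma 1(i) and (ii) give $\operatorname{Var}F\lesssim R^2$. By Lemma 3, and then by convexity and stationarity in $b$,
$$\mathbb EF=\mathbb E\Psi(v+\xi_0Z)\ge\mathbb E\Psi\big((V+\xi_0^2)^{1/2}g\big)-L/m\ge\mathbb E\Psi(v)+\xi_0^2/2-L/m.$$
Since $\mathcal C_{m-1}(K')\ge2\mathbb E_v\Psi_{K',m-1}(v)-V$, the result follows with $\mathcal M=2(F-\mathbb EF)$. ∎

*Proof of (a).* Condition on $\xi$, which satisfies $\|\xi\|_\infty\lesssim1$ w.o.p. Order the rows by increasing $|\xi_i|$, so that $\sum_{i>k}\xi_i^2\ge N-k$. Let $K_k$ be the set of points of $K$ solving the first $k$ equations. Put $M=\lceil\delta NR^2\rceil$ and $m_k=N-k+M$.

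By (6), $\mathcal C_{m_0}(K)\ge N+2M$. Apply Proposition 1 successively for as long as
$$\mathcal C_{m_k}(K_k)\ge M+\sum_{i>k}\xi_i^2,$$
the right side being at least $m_k$. By Doob's inequality, the largest accumulated error has mean $O((NR^2)^{3/4})$. It exceeds $M$ with probability at most $\delta$. Otherwise the induction reaches $k=N$, and $K_N\ne\emptyset$. ∎

### B.3 Concentrating the noise in one Gaussian constraint

We turn to (b) and (c). Let $\sigma_1=cR\le1/2$. Take $t$ uniform on the sphere of radius $(N(1-\sigma_1^2))^{1/2}$, and an independent $z\sim\mathcal N(0,I_N)$. By rotation invariance we can write $t+\sigma_1z=\gamma\xi$, where $|\gamma-1|\le LR/\sqrt N$ w.o.p.

The union of the sets $\gamma K$ over this range of $\gamma$ is convex. It satisfies (7) with other constants, since the additional error is $O(R\sqrt N)$. We may thus take the noise to be $t+\sigma_1z$.

Condition on $t$, with $|t_k|\lesssim1$ in increasing order. Now put
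$$M=\delta^2NR^2,\qquad V_k=M+\sum_{i>k}t_i^2\ge M+\tfrac34(N-k),\qquad n=\lfloor(1-\delta)N\rfloor.$$
Note that $L(R\sqrt N+\delta^{-2})\le M$. Start from an independent $v_N\sim\mathcal N(0,MI)$. For $k=N,\dots,1$, apply Lemma 3 to $Y_k=v_k+t_kZ_k$, where $Z_k$ is the $k$-th row. This produces $a_k$ and $v_{k-1}\sim\mathcal N(0,V_{k-1}I)$.

Let $\mathcal G_{k-1}$ be generated by $(Y_i,v_{i-1})_{i\le k}$ and $(Z_i,z_i)_{i<k}$. These variables depend on $Z_k$ only through $Y_k$. So, given $\mathcal G_{k-1}$, the vector $\bar Z_k=Z_k-a_k$ is centered and $z_k$ is an independent standard Gaussian. For $k\le n$ we have $t_k^2/V_k\le N^{-1/2}$. Lemma 2 and the Markov property of the localization show that, w.o.p., the conditional law of $\bar Z_k$ is $(N^{-1/2},LN^{-1/2})$-good.

Define the $\mathcal G_0$-measurable convex set
$$T=\sigma_1^{-1}\{w\in K:\langle v_0,w\rangle\ge V_0-3M\}\subset CB.$$
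For any set $S$, let $S_k=\{w\in S:|\langle\bar Z_i,w\rangle-z_i|\le L\delta\text{ for all }i\le k\}$. We keep the notation $K_k$ for the exact solution sets.

**Proposition 2.** *Let $\hat w\in K$ be a solution of maximal norm, if one exists. W.o.p., $\hat w/\sigma_1\in T_n$. Moreover, writing $\rho$ for $\rho/\sigma_1$, for all $x\le C$ with $T\cap xB\ne\emptyset$,*
$$D(T\cap xB)^2\le N\big(1+x^2-c(x-\rho)^2+\epsilon'\big),\tag{11}$$
*where $\epsilon'=-c\epsilon$ in case (b) and $\epsilon'=C\epsilon$ in case (c).*

*Proof.* The set $K_{k-1}$ is independent of $(Y_k,v_{k-1})$. Lemma 3 gives
$$\|Y_k-v_{k-1}\|_{K_{k-1}}+\|a_k-t_kY_k/V_k\|_{K_{k-1}}\lesssim V_k^{-3/2}\bar D(K_{k-1}).\tag{12}$$

We show by induction that $\bar D(K_k)\le C\delta^{-2}\sqrt{V_k}$ whenever $K_k\neq\emptyset$. If this holds below $k$, the errors (12) up to index $k$ sum to $O(\delta^{-2})$. Summing the equations with weights $t_i$ then gives
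$$|\langle v_j-v_k,w\rangle-(V_j-V_k)|\le M\qquad(w\in K_k,\ j\le k).\tag{13}$$
By (7) and Gaussian concentration, $h_K(v_0)\le V_0+CNR^2$. Since $v_k$ is independent of $K_k$,
$$\sqrt{V_k}\,D(K_k)\le h_{K_k}(v_k)+M\le h_K(v_0)-V_0+V_k+2M\le C\delta^{-2}V_k.$$
This closes the induction.

The point $\hat w$ is independent of $v_N$, so $|\langle v_N,\hat w\rangle|\le M$. By (13), $|\langle v_j,\hat w\rangle-V_j|\le3M$ for all $j$. For $k\le n$, (12) gives
$$\langle a_k,\hat w\rangle=t_k+O(M/V_k)=t_k+O(\delta R^2).$$
Hence $\hat w/\sigma_1\in T_n$.

For (11), let $D^\sharp=D(\sigma_1T\cap xB)$ and $0\le u\le C\sqrt N$. Concentration in $v_0$ gives
$$uD^\sharp+V_0-3M\le\mathbb E_gh_{K\cap xB}(v_0+ug)\le\sqrt{V_0+u^2}\,D(K\cap xB)+M.$$
This holds simultaneously for $x$ in a fine grid and, by continuity, for all $u$. Take $u=D^\sharp$ and use $ab\le(a^2+b^2)/2$. We get $(D^\sharp)^2\le D(K\cap xB)^2-V_0+8M$. Insert (7), extend to all $x$ by monotonicity, and divide by $\sigma_1^2$. ∎

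### B.4 The cost of one equation for an arbitrary set

Let $G_U=\sqrt{U+\chi}\,g$, where $\chi$ is independent and uniform on $[N^{0.9},2N^{0.9}]$. For a compact $S$ and a continuous function $\pi$, put
$$\Phi_S(\pi,U)=\mathbb E\max_{w\in S}\big[\pi(w)+\langle G_U,w\rangle\big],\qquad\Phi_\emptyset=-\infty.$$

**Proposition 3.** *Let $Z$ have a centered $(N^{-1/2},LN^{-1/2})$-good law, and let $z\sim\mathcal N(0,1)$ be independent. Let $S\subset CB$ be compact with $D(S)\le C\sqrt N$, and let $S'=\{w\in S:|\langle Z,w\rangle-z|\le L\delta\}$. For $\|y\|\le\rho\le C$, $\kappa\in[0,1]$ and $U\ge0$,*
$$\Phi_{S'}(\pi,U)\le\Phi_S\big(\pi-\langle y,\cdot\rangle,\ U+1+\rho^2+4\kappa^2\big)-1-c\kappa\operatorname{dist}(y,S)+L\delta+\mathcal M,$$
*where $\mathbb E\mathcal M=0$ and $\mathbb E\mathcal M^2\lesssim N^{0.1}$.*

*Proof.* Put $u=z-\langle Z,y\rangle$ and $\psi(w)=|\langle Z,w\rangle-z|$. Since $\psi\le L\delta$ on $S'$,
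$$\Phi_{S'}(\pi,U)\le\Xi-uz+L\delta(|u|+1),\qquad\Xi=\mathbb E_{G_U}\max_S\big[\pi+\langle G_U+uZ,\cdot\rangle-\kappa\psi\big].$$
Let $\mathcal M$ be the right side of this inequality minus its mean. As $\mathbb E[uz]=1$, it remains to bound the mean and variance of $\Xi$.

**Step 1: conditional small ball.** Let $\mathcal H$ be generated by $\chi$, $u$ and $G_U+uZ$. Given $\mathcal H$, the law of $Z$ is proportional to $e^{-(u+\langle x,y\rangle)^2/2}\,\nu'(dx)$, where $\nu'$ is the posterior of Lemma 3 with $t=u$.

For each fixed $|t|\le C$, w.o.p. that posterior is regular and its mean $a$ satisfies $|\langle a,y\rangle|\le1$. The density of $u$ given $Z$ is at most $1$. So the same holds for $t=u$ on $\{|u|\le C\}$, an event of probability at least $1/2$.

On this event, apply the Paley–Zygmund inequality to $\psi(w)=|\langle Z,w-y\rangle-u|$. It gives $\nu'\{\psi(w)\ge c\|w-y\|\}\ge c_1$ for every $w$. By Chebyshev's inequality, the exponential weight is at least $c$ outside a set of $\nu'$-measure $c_1/2$. Hence $\mathbb E[\psi(w)\mid\mathcal H]\ge c\|w-y\|$.

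Symmetrize $\psi$ conditionally on $\mathcal H$ with an independent sign $\varsigma$. Then apply the contraction inequality for this single sign. With $\tilde u=u+2\kappa\varsigma$ and $F(x)=\Phi_S(\pi+\langle x,\cdot\rangle,U)$, we obtain
$$\mathbb E\Xi\le\mathbb EF(\tilde uZ)-c\kappa\operatorname{dist}(y,S).\tag{14}$$

**Step 2: Gaussian replacement.** Let $\Gamma(U)=\Phi_S(\pi,U)$, $\bar w=\nabla F(0)$ and $F_0(x)=F(x)-F(0)-\langle\bar w,x\rangle\ge0$.

For fixed $\chi$, the $U$-derivative of the expected maximum lies in $[0,D(S)/(2\sqrt{U+\chi})]$. Averaging over $\chi$ gives $0\le\Gamma'\le CN^{0.05}$ and $|\Gamma''|\le CN^{-0.85}$. For $|t|\lesssim1$, Lemma 3 therefore yields
$$\mathbb EF_0(tZ)\le t^2\Gamma'(U)+LN^{-0.45}.$$
Gaussian smoothing gives $\|\nabla^2F_0\|_{\rm op}\le CN^{-0.45}$, so $\|\nabla F_0\|^2\le CN^{-0.45}F_0$. By Lemma 1(ii), $\operatorname{Var}F_0(tZ)\lesssim N^{-0.4}$.

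The map $t\mapsto F_0(tZ)$ is monotone on each half-line, and $|\tilde u|\lesssim1$ w.o.p. Round $\tilde u$ away from zero to a grid of mesh $N^{-0.15}$. The rounding costs $O(N^{-0.1})$. The largest deviation from the mean over the grid has expectation $O(N^{0.075-0.2})$. Thus
$$\mathbb EF_0(\tilde uZ)\le\Gamma'(U)\,\mathbb E\tilde u^2+LN^{-0.1}.$$

Put $b=1+\rho^2+4\kappa^2$. The covariance of $Z$ is $I+O(N^{-1/2})$, so $\mathbb E\tilde u^2\le b+LN^{-1/2}$ and $\mathbb E[\tilde uZ]=-y+O(N^{-1/2})$. Hence
$$\mathbb EF(\tilde uZ)\le\Gamma(U)-\langle y,\bar w\rangle+b\Gamma'(U)+L\delta.$$
Let $w_G$ be the maximizer defining $\Gamma(U)$, whose mean is $\bar w$. Testing with $w_G$ shows that the right side is at most $\Phi_S(\pi-\langle y,\cdot\rangle,U+b)+L\delta$. With (14), this bounds the mean.

For the variance, note that
$$-\kappa\,\mathbb E_{G_U}\psi(w_G)\le\Xi-F(0)-u\langle Z,\bar w\rangle\le F_0(uZ).$$
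Both ends, and $u\langle Z,\bar w\rangle$, have $L^2$-norm $O(N^{0.05})$. ∎

We apply Proposition 3 to the rows $\bar Z_k$, conditionally on $\mathcal G_{k-1}$. The resulting terms $\mathcal M$ are martingale differences. Any such sum is at most $\delta N$ with probability $1-\delta$.

**Proposition 4.** *Let $S\subset T$ be compact, convex and $\mathcal G_0$-measurable. Let $N/2\le k\le n$ and $0\le U\le CN$. Suppose that*
$$\gamma:=\max_x\Big(D(S\cap xB)-\sqrt{U+k(1+x^2)}\Big)\le0.$$
*With probability $1-C\delta$, either $S_k=\emptyset$ or $\sqrt U\,D(S_k)\le U+c\sqrt N\gamma+L\delta N$.*

*Proof.* Let $x_0\le C$ attain $\gamma$, and put $\pi_m=-mx_0\|\cdot\|$. We first claim the following. For a compact convex $S$, a vector $v$ and a centered random vector $G$, there is $\|y\|\le x_0$ with
$$\mathbb E\max_S\big[\pi_m+\langle v+G-y,\cdot\rangle\big]\le\mathbb E\max_S\big[\pi_{m+1}+\langle v+\tfrac{m+1}mG,\cdot\rangle\big].\tag{15}$$
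By the minimax theorem, the right side equals $\mathbb Eh_S(\Upsilon)$, where $\Upsilon=v+\frac{m+1}mG-(m+1)y_G$ and $\|y_G\|\le x_0$. Take $y=\mathbb Ey_G$. The left side is at most
$$\mathbb Eh_S(v+G-y-my_G)=\mathbb Eh_S\Big(\frac{m\Upsilon+\mathbb E\Upsilon}{m+1}\Big)\le\mathbb Eh_S(\Upsilon),$$
which proves (15).

In law, $G_{U'}=v+G_0$ with $v\sim\mathcal N(0,U'I)$ independent. For each $v$, apply Proposition 3 to $\pi_m+\langle v,\cdot\rangle$ with $U=\kappa=0$ and $\rho=x_0$. Use the vector $y$ given by (15) for $S_{j-1}$ and $G=G_{1+x_0^2}$. If $m\ge\delta N$, the factor $(m+1)/m$ adds at most $\delta$ to the variance. Averaging over $v$ gives
$$\Phi_{S_j}(\pi_m,U')\le\Phi_{S_{j-1}}(\pi_{m+1},U'+1+x_0^2+\delta)-1+L\delta+\mathcal M_j.$$

Iterate from $j=k$, $m=\delta N$ and $U'=U$, and set $b=(U+k(1+x_0^2))^{1/2}$. If $S_k\neq\emptyset$, we get
$$\sqrt U\,D(S_k)\le\mathbb E\max_S\big[b\langle g,w\rangle-kx_0\|w\|\big]-k+L\delta N.$$
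By Gaussian concentration over a grid of radii, the expectation is at most $\max_x[bD(S\cap xB)-kx_0x]+L\sqrt N$. By concavity and the optimality of $x_0$, this maximum is attained at $x_0$. It equals $b(b+\gamma)-kx_0^2=U+k+b\gamma$. ∎

### B.5 End of the proof of Theorem 2

*Proof of (b).* Take $S=T$, $k=n$ and $U=0$ in Proposition 4. By (11), $\gamma\le-c\epsilon\sqrt N$. Since $\epsilon\ge L\delta$, this forces $T_n=\emptyset$. By Proposition 2 there is no solution. ∎

*Proof of (c).* We may assume $\epsilon\le c$. Reserve the last $m=\lceil\epsilon^{2/3}N\rceil$ of the $n$ rows, and let $k=n-m$. Suppose $T_k\ne\emptyset$. Since $m(x^2-\rho^2)\le cN(x-\rho)^2+Cm^2/N$, (11) gives
$$D(T\cap xB)^2\le k(1+x^2)+U,\qquad U=m(1+\rho^2)+C\epsilon N.$$
Proposition 4 then yields
$$D(T_k)^2\le m(1+\rho^2)+C\epsilon N.\tag{16}$$

For $x\le x_1:=\rho-C\epsilon^{1/3}$, (11) gives $D(T\cap xB)^2\le k(1+x^2)-m$. Proposition 4 with $S=T\cap x_1B$ and $U=0$ shows that $T_k$ misses $x_1B$. Let $y$ be the point of least norm in $T_k$, shrunk to norm $\rho$ if it is longer. By convexity,
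$$\langle y,w\rangle\ge\rho^2-C\epsilon^{1/3}\qquad(w\in T_k).\tag{17}$$

Put $\kappa=\epsilon^{1/6}$ and $S=\{w\in T_k:\|w\|\ge\rho+C_1\kappa\}$, so that $\operatorname{dist}(y,S)\ge C_1\kappa$. Apply Proposition 3 to the $m$ reserved rows with this fixed $y$. If $S_n\neq\emptyset$, then
$$0\le\Phi_{S_n}(0,0)\le\Phi_S\big(-m\langle y,\cdot\rangle,\ m(1+\rho^2+4\kappa^2)\big)-m-cC_1\kappa^2m+L\delta N.$$
By (16), (17) and $ab\le(a^2+b^2)/2$, the first term on the right is at most
$$m+2\kappa^2m+C\epsilon^{1/3}m+C\epsilon N\le m+C\kappa^2m.$$
This is a contradiction for large $C_1$. Every point of $T_n$ thus has norm at most $\rho+C_1\epsilon^{1/6}$. Proposition 2 concludes the proof after undoing the scaling. All failure probabilities sum to $O(\delta)\le\epsilon$. ∎

## C Technical Background

### C.1 Tools from stochastic localization

We use Klartag's theorem [Kla23]: a log-concave law on $\mathbb R^p$ with covariance $A$ satisfies $\operatorname{Var}F\le C\log(ep)\|A\|_{\rm op}\,\mathbb E\|\nabla F\|^2$ for all locally Lipschitz $F$. The recent dimension-free bound (see [BKL26]) is not needed.

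*Proof of Lemma 1.* In the log-concave case, (i) is Borell's lemma. Parts (ii) and (iii) follow from the Poincaré inequality for $(Z,g)$.

In the product case, (i) follows from Hoeffding's inequality and expansion of the fourth moment. Part (ii) follows from the Efron–Stein inequality.

For (iii), the coordinates of $Z$ remain independent and bounded given $Y$. So $A=\operatorname{Cov}(Z\mid Y)\preceq LI$, and the conditional variance is at most $L\|F(Y)\|^2$. The negative log-density of $Y$ has Hessian $I/M_0-t^2A/M_0^2\succeq I/(2M_0)$ for a suitable $M_0\lesssim1$. Thus $Y$ has Poincaré constant at most $2M_0$. Apply this to $\langle\mathbb E[Z\mid Y],F(Y)\rangle$, whose gradient is $tAF/M_0+\nabla F^\top\mathbb E[Z\mid Y]$, and use Jensen's inequality. ∎

*Proof of Lemma 2.* We have $\nu_s(dx)\propto e^{\langle\theta_s,x\rangle-s\|x\|^2/2}\nu(dx)$. This preserves log-concavity and product structure. In the product case, w.o.p. each coordinate density changes by a factor at most $2$ for $s\le1/L$. So $\nu_s$ stays regular until $\|A_s-I\|_{\rm op}$ reaches $1/2$, and we stop at that time.

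The innovation $\mathsf W_s=\theta_s-\int_0^sa_u\,du$ is a Brownian motion, and $d\nu_s(x)=\langle x-a_s,d\mathsf W_s\rangle\nu_s(x)$. Let $\mathsf T$ and $\mathsf Q$ be the third and fourth cumulant tensors of $\nu_s$. Itô's formula gives $da=A\,d\mathsf W$ and, summing over $l$,
$$dA_{ij}=\mathsf T_{ijl}\,d\mathsf W_l-(A^2)_{ij}\,ds,$$
$$d\mathsf T_{ijk}=\mathsf Q_{ijkl}\,d\mathsf W_l-(A_{il}\mathsf T_{ljk}+A_{jl}\mathsf T_{ilk}+A_{kl}\mathsf T_{ijl})\,ds.$$

The tensor $\mathsf Q$ has operator norm $O(1)$ both as a $p^2\times p^2$ matrix and as a $p\times p^3$ matrix. For products this holds because $\mathsf Q$ is diagonal. In the log-concave case, let $x$ have the centered law $\nu_s$. For symmetric matrices $U,U'$ and a symmetric 3-tensor $J$,
$$\mathsf Q(U,U')=\operatorname{Cov}(x^\top Ux,x^\top U'x)-2\operatorname{tr}(UAU'A),$$
$$\mathsf Q(w,J)=\operatorname{Cov}\big(\langle x,w\rangle,\ \langle J,x^{\otimes3}-3A\otimes x\rangle\big).$$
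The Poincaré inequality gives $\operatorname{Var}(x^\top Ux)\lesssim\|U\|_F^2$. The partial derivatives of the cubic are centered quadratic forms. A second application therefore bounds its variance by $L\|J\|_F^2$.

We use the following standard bound, obtained from Itô's formula for the trace exponential of the symmetric dilation. Suppose predictable matrices $H_l$, of size polynomial in $p$, satisfy $\|\sum H_lH_l^\top\|_{\rm op},\|\sum H_l^\top H_l\|_{\rm op}\le h^2$. Then w.o.p. $\|\int_0^u\sum H_l\,d\mathsf W_l\|_{\rm op}\lesssim h\sqrt s$ for all $u\le s$.

By symmetry, $\mathsf T=0$ at time $0$. This bound and Gronwall's lemma give $\|\mathsf T\|_{\rm op}\lesssim\sqrt s$ on $[0,s]$, viewing $\mathsf T$ as a $p\times p^2$ matrix. Applying the bound again gives $\|A-I\|_{\rm op}\lesssim s$ on $[0,s]$. In particular, the stopping time is not reached. ∎

*Proof of Lemma 3.* The case $t=0$ is trivial. Otherwise put $\theta_s=tY/V=sZ+tv/V$, and fill in the path on $[0,s]$ with an independent Brownian bridge. This realizes the localization process, and
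$$a=\int_0^sA_u\,d\mathsf W_u,\qquad\theta_s=\int_0^s\big(I+(s-u)A_u\big)\,d\mathsf W_u.$$
The vector $\int_0^s(1+s-u)\,d\mathsf W_u$ is Gaussian with variance $s+s^2+s^3/3$. Rescale it to variance $s+s^2$ and multiply by $V/t$ to obtain $v'$. Then $t(Y-v')/V$, $a-\theta_s$ and $a$ are stochastic integrals. W.o.p. their integrands are symmetric with norms at most $Cs\alpha$, $C\alpha$ and $2$, respectively.

We conclude with Maurey's decomposition, as used in [EL14]. If $H$ is symmetric with $\|H\|_{\rm op}\le h$, and $\mathsf W'$ is an independent Brownian motion, then
$$g_\pm=\frac1{\sqrt s}\Big(\int_0^s\frac Hh\,d\mathsf W\pm\int_0^s\Big(I-\frac{H^2}{h^2}\Big)^{1/2}d\mathsf W'\Big)$$
are standard Gaussian vectors, and $\int_0^sH\,d\mathsf W=h\sqrt s\,(g_++g_-)/2$. Finally, $\|g_\pm\|_K\lesssim\bar D(K)$ w.o.p. ∎

### C.2 Existence of a solution to the mean-field equations

Let $f$ be finite with a unique minimizer, so that it grows at least linearly. Put $\tilde f(w)=f(\beta^\star+\Sigma^{-1/2}w)$. For $W\in L^2$, a function of $g$, put
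$$J(W)=(\sigma^2+\|W\|_{L^2}^2)^{1/2}-\mathbb E\langle g,W\rangle/\sqrt N.$$
Following [CMW23], minimize $\mathbb E\tilde f(W)+J(W)_+^2/(2\lambda)$. For $\lambda=0$, minimize $\mathbb E\tilde f(W)$ subject to $J\le0$. When $p>N$, a large multiple of a truncation of $g$ is strictly feasible.

On a sublevel set, $\mathbb E\|W\|$ and $J(W)$ are bounded above. Splitting $\mathbb E\langle g,W\rangle$ according to the size of $\|g\|$ then bounds $\|W\|_{L^2}$. So a minimizer $W$ exists.

It also minimizes $\mathbb E\tilde f+\gamma J$ for a multiplier $\gamma\ge0$ with $\lambda\gamma=J(W)_+$. If $\gamma=0$, then $W$ is constant and $J(W)>0$, a contradiction. Hence $\gamma>0$ and $J(W)=\lambda\gamma$. Set $\tau=(\sigma^2+\|W\|_{L^2}^2)^{1/2}$ and $\lambda_\star=\tau/\gamma$. The pointwise optimality condition says that $W=\eta$, and (1) follows. ∎
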